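\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\ol#1{\overline{#1}}
\def\wh#1{\widehat{#1}}
\def\bbZ{\mathbb{Z}}\def\bbQ{\mathbb{Q}}\def\bbR{\mathbb{R}}\def\bbC{\mathbb{C}}\def\bbH{\mathbb{H}}
\def\cO{\mathcal{O}}\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\sM{\mathscr{M}}\def\sD{\mathscr{D}}\def\sE{\mathscr{E}}
\def\frH{\mathfrak{H}}\def\bH{\mathbf{H}}
\def\pol{\boldsymbol{\operatorname{pol}}}
\def\fin{\mathrm{fin}}
\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\vol}{vol}

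\begin{document}
\title[The polylogarithm and Shimura curves]{The polylogarithm on a product of quaternionic abelian surfaces and the Beilinson conjecture for Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct integral classes in the motivic cohomology of the Kuga--Sato varieties over a compact Shimura curve over $\bbQ$. Their regulators give the derivatives of $L$-functions predicted by Beilinson, in every weight $\geq2$ and at every nonpositive integer. The classes are obtained from the equivariant polylogarithm on a power of the universal abelian surface.
\end{abstract}
\subjclass[2020]{11G55, 11F67, 14G35, 19F27}
\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

The polylogarithms on the multiplicative group and on elliptic curves supply the motivic classes behind the Beilinson conjecture \cite{Bei85} for Dirichlet characters and for modular curves. Huber and Kings \cite{HK18} defined the polylogarithm on a commutative group scheme of any dimension $g$. Bannai, Hagihara, Yamada and Yamamoto \cite{BHYY} represented its Hodge realization on $\mathbb{G}_{\mathrm m}^g$ by an explicit triple of differential forms, and their sequel with Bekki and Ohshita \cite{BBH} proposes to use it for new cases of the conjecture. The difficulty is that the polylogarithm has degree $2g-1$, which for $g>1$ is too large for the motives of interest. We show in this article that the polylogarithm for $g>1$ does give new cases of the conjecture, namely for the Kuga--Sato varieties over compact Shimura curves.

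Let $B$ be an indefinite quaternion division algebra over $\bbQ$. Let $C_N$ be the associated Shimura curve over $\bbQ$ of level $N\geq3$, and let $A^k$ be the $k$-fold fiber power of the universal abelian surface over $C_N$. Let $f$ be a newform of weight $j+2\geq2$ and arbitrary character, with field of coefficients $E$. For an integer $l\geq0$, put $k=j+2l$. The form $f$ cuts out an $E$-vector space
\[
 \bH_f\subset H^{3k+1}(A^k(\bbC),\bbQ(2k)),
\]
which is a sum of copies of the Betti realization of the motive of $f$, twisted by $j+l$ (see Definition \ref{def: Hf}). It is nonzero for suitable $N$ whenever $f$ has a Jacquet--Langlands transfer to $B^\times$. The function $L(f,s)$, viewed as taking values in $E\otimes\bbC$, has a simple zero at $s=-l$.

\begin{theorem}[=Theorem \ref{thm: main}]\label{thm: intro}
The image of the Beilinson regulator
\[
 r\colon H^{3k+2}_{\sM/\bbZ}(A^k,\bbQ(2k+2))\rightarrow H^{3k+1}(A^k(\bbC),\bbR(2k+1))^+
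\]
contains $L'(f,-l)\cdot\bH_f(1)^+$.
\end{theorem}

Here $H_{\sM/\bbZ}$ is the integral part of motivic cohomology \cite{Sch00}, and $+$ denotes the invariants of the de Rham conjugation. This is the weak form of the Beilinson conjecture for the motive of $f$ in $A^k$.

For modular curves, the corresponding theorem is due to Beilinson \cite{Bei86} in weight two, and to Deninger--Scholl \cite{DS91} and Gealy \cite{Gea06} in higher weight. Their classes are built from Eisenstein symbols, which require cusps, and $C_N$ has none. Ramakrishnan \cite{Ram86} treated Shimura curves in weight two by transporting Beilinson's classes along an isogeny of Jacobians. In higher weight, such a transport requires an algebraic cycle inducing the Jacquet--Langlands correspondence. As far as we know, neither this cycle nor the classes of Theorem \ref{thm: intro} have been constructed before for $j>0$. Our proof makes no use of modular curves.

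We take the polylogarithm with constant coefficients on $A\times A^k$, which has relative dimension $g=2k+2$. It is equivariant for a group $\Pi$ of finite index in $\cO^k\rtimes\cO^\times$, where $\cO\subset B$ is a maximal order. We restrict it to $0\times A^k$, on which $\Pi$ acts trivially, and lower its degree by pairing with $H_{k+1}(\Pi,\bbQ)$. The regulator turns out to be a zeta integral of Godement and Jacquet (Theorem \ref{thm: regulator}).

Equivariant polylogarithms were used for critical $L$-values by Beilinson--Kings--Levin \cite{BKL18} and Kings--Sprang \cite{KS}. The closest precedent for our construction is the work of Sharifi and Venkatesh \cite{SV24}, who obtained classes in $K_2$ of modular curves from the action of $\mathrm{GL}_2(\bbZ)$ on the square of an elliptic curve. For Eisenstein cocycles as kernels on a product of two symmetric spaces, see Bergeron--Charollois--Garc\'ia \cite{BCG20}. Our use of Fourier series follows Nori \cite{Nor95} and Levin \cite{Lev00}.

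We do not prove that our classes span the motivic cohomology. We also obtain no result over totally real fields other than $\bbQ$. In particular, the Beilinson conjecture for Hecke characters of totally real fields, which is the goal of \cite{BBH}, is not proved here.

\tableofcontents

In \S\ref{sec: pol}, we define the equivariant polylogarithm of an abelian scheme and represent its Hodge realization by a triple of currents. In \S\ref{sec: KS}, we recall the theory of Shimura curves and construct the motivic classes. Their regulators are calculated in \S\ref{sec: reg}, and the main theorem is proved in \S\ref{sec: main}.

\section{Equivariant Polylogarithm}\label{sec: pol}

In this section, we construct the polylogarithm of an abelian scheme with an action of a group. Only its part with constant coefficients, studied for example in \cite{KR17}, will be needed.

\subsection{Equivariant Cohomology}

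For a regular separated scheme $U$ of finite type over $\bbZ$ or $\bbQ$, let $H^m_\sM(U,\bbQ(n))=K_{2n-m}(U)^{(n)}_\bbQ$. These are the cohomology groups of a presheaf of complexes $R\Gamma_\sM(-,\bbQ(n))$, and they satisfy absolute purity \cite[\S14]{CD19}. For a complex manifold $U$, let $\sE^\bullet(U)$ be the complex of $C^\infty$ forms, and put
\[
 R\Gamma_\sD(U,\bbR(n)):=\Cone\bigl((2\pi i)^n\sE^\bullet_\bbR(U)\oplus F^n\sE^\bullet(U)\rightarrow\sE^\bullet(U)\bigr)[-1].
\]
As in \cite{BHYY}, we write a cocycle as a triple $(\alpha,\eta,\xi)$, where $\eta\in(2\pi i)^n\sE^m_\bbR$ and $\xi\in F^n\sE^m$ are closed and $d\alpha=\eta-\xi$. We impose no growth conditions. For projective $U$, this complex gives the usual real Deligne cohomology.

By \cite{HS15}, the Beilinson regulator $r$ is induced by a morphism in the derived category of presheaves on smooth $\bbQ$-schemes. After forgetting the growth conditions used there, its target is $U\mapsto R\Gamma_\sD(U(\bbC),\bbR(n))$.

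Let $\Pi$ be a group acting freely, properly and cocompactly on a contractible manifold $\cE$. Then $\Pi$ has finite cohomological dimension.

\begin{definition}
If $\Pi$ acts on $U$, we let $H^m(U/\Pi):=H^m\bigl(R\Gamma(\Pi,R\Gamma(U))\bigr)$ in either theory. We use the same notation for cohomology with supports.
\end{definition}

The regulator extends to these groups, and there is a convergent spectral sequence
\begin{equation}\label{eq: HS}
 H^p(\Pi,H^q(U))\Longrightarrow H^{p+q}(U/\Pi).
\end{equation}
If $\Pi$ acts trivially on $U$, we have a slant product $H^m(U/\Pi)\otimes H_q(\Pi,\bbQ)\to H^{m-q}(U)$, compatible with $r$.

The group $H^m_\sD(U/\Pi,\bbR(n))$ is calculated by triples of $\Pi$-invariant forms on $U\times\cE$, where $F^\bullet$ counts the holomorphic differentials on $U$. Indeed, pullback from $U$ to $U\times\cE$ is a quasi-isomorphism on each of the three complexes by the Poincar\'e lemma along $\cE$, and the modules of forms on $U\times\cE$ are $\Pi$-acyclic by a partition of unity. In this description, the slant product is integration over a cycle in $\cE/\Pi$.

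\subsection{The Polylogarithm Class}

Let $S$ be a regular scheme as above, and let $X\to S$ be an abelian scheme of relative dimension $g$ on which $\Pi$ acts by automorphisms of $S$-groups. Let $T\subset X(S)$ be a finite subgroup fixed pointwise by $\Pi$. For $\varphi\colon T\to\bbQ$ with $\sum_t\varphi(t)=0$, we put
\[
 D_\varphi:=\sum_{t\in T}\varphi(t)[t(S)],\quad Z:=\bigcup_{t\in T}t(S),\quad U:=X\setminus Z,\quad U_\varphi:=X\setminus\bigcup_{\varphi(t)\neq0}t(S).
\]
The group $T$ acts on $X$ and $U$ by translations, which commute with $\Pi$. For a $\bbQ[T]$-module $V$, let $V^\flat$ be the kernel of $\sum_{t\in T}t$. This is an exact functor.

In this subsection, $H^m$ denotes $H^m_\sM(-,\bbQ(g))$. If $S$ is smooth and projective over $\bbQ$, it may also denote $H^m_\sD(-,\bbR(g))$ of the complex points.

\begin{lemma}\label{lem: basic}
\textup{(1)} For $X'\subset X$ open and $m<2g$, we have $H^m_{Z\cap X'}(X')=0$.

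\textup{(2)} The group $T$ acts trivially on $H^m(X)$ for all $m$.
\end{lemma}

\begin{proof}
(1) In the motivic case, stratify $Z\cap X'$ by regular schemes $Z'$ of codimension $c\geq g$. By purity, $Z'$ contributes $H^{m-2c}_\sM(Z',\bbQ(g-c))$, which is zero unless $c=g$ and $m=2g$. In the analytic case, $Z$ is a submanifold of codimension $g$. The local cohomology of a constant sheaf vanishes in degrees $<2g$. That of $\Omega^p_X$ vanishes in degrees $<g$, so that of the complex $\Omega_X^{\geq g}$ vanishes in degrees $<2g$.

(2) Let $n=|T|$. The composite of a translation by $T$ with $[n]$ is $[n]$, so it suffices to show that $[n]^*$ is surjective. In the motivic case, the motive of $X$ over $S$ is a finite sum of motives on which $[n]$ acts by powers of $n$ \cite{AHP16}. In the analytic case, $[n]^*$ is an automorphism of the Hodge structures $H^m(X(\bbC),\bbR)$, hence of Deligne cohomology.
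\end{proof}

\begin{proposition}\label{prop: pol}
There is a unique class $\pol_\varphi\in H^{2g-1}(U_\varphi/\Pi)$ whose restriction to $U$ lies in $H^{2g-1}(U/\Pi)^\flat$ and has residue $[D_\varphi]\in H^{2g}_Z(X)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem: basic}, the residue $H^m(U)^\flat\to H^{m+1}_Z(X)^\flat$ is an isomorphism, and both sides vanish for $m<2g-1$. Hence \eqref{eq: HS} gives
\[
 H^{2g-1}(U/\Pi)^\flat\cong\bigl(H^{2g}_Z(X)^\flat\bigr)^\Pi.
\]
The class $[D_\varphi]$ lies in the right hand side, so we obtain a unique class on $U$. For $Z'=Z\cap U_\varphi$, Lemma \ref{lem: basic} (1) and the analogue of \eqref{eq: HS} with supports give an exact sequence
\[
 0\rightarrow H^{2g-1}(U_\varphi/\Pi)\rightarrow H^{2g-1}(U/\Pi)\rightarrow H^{2g}_{Z'}(U_\varphi)^\Pi.
\]
Since $D_\varphi$ restricts to zero on $U_\varphi$, our class extends uniquely.
\end{proof}

We call $\pol_\varphi$ the \emph{equivariant polylogarithm class}. The regulator respects cycle classes, so by uniqueness it maps the motivic polylogarithm to the analytic one.

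\subsection{Explicit Construction of the Hodge Realization}\label{ssec: explicit}

Assume that $S$ is smooth and projective over $\bbQ$. We write $S$ and $X$ also for their complex points. Let $H_\bbZ$ be the local system of first homology groups of the fibers. Locally on $S$, we have a real analytic isomorphism $X\cong S\times H_\bbR/H_\bbZ$ in which the slices $S\times\{x\}$ are complex submanifolds. Let $\Omega_X$ be the pullback of the invariant volume form of total volume one on $H_\bbR/H_\bbZ$. It is a closed form of type $(g,g)$. The subbundle $F^0\subset H_\bbC$ consists of the vertical tangent vectors of type $(0,1)$.

For a nonzero local section $\lambda$ of $H_\bbZ^\vee$, let $e_\lambda=\exp(2\pi i\lambda(x))$. Let $v$ be a smooth $H_\bbC$-valued function of $s\in S$ and of auxiliary real parameters, such that $\lambda(v)=1$. We regard $v$ as a vertical vector field, and we let $d$ act on the parameters as well. On forms invariant under translation, the Lie derivative $L_v=d\iota_v+\iota_vd$ is the nilpotent derivation which replaces $dx$ by $dv$. We define
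\begin{align*}
 \xi_\lambda(v)&:=e_\lambda\sum_{m\geq0}\frac{(-1)^m}{(2\pi i)^{m+1}}\,\iota_vL_v^m\Omega_X,&
 \psi_\lambda(v)&:=\int_{t\in[0,1]}\xi_\lambda\bigl((1-t)v+t\ol v\bigr),
\end{align*}
where the integral is integration along the fiber $[0,1]$.

\begin{lemma}\label{lem: xi}
We have
\[
 d\xi_\lambda(v)=e_\lambda\Omega_X,\qquad d\psi_\lambda(v)=\xi_\lambda(\ol v)-\xi_\lambda(v),\qquad \ol{\xi_\lambda(v)}=\xi_{-\lambda}(-\ol v).
\]
If $v$ takes values in $F^0$, then $\xi_\lambda(v)\in F^g$.
\end{lemma}

\begin{proof}
For a translation invariant form $\beta$, we have $L_v(e_\lambda\beta)=e_\lambda(2\pi i+L_v)\beta$. Hence $L_v$ is invertible on the complex of such forms $e_\lambda\beta$, and $\xi_\lambda(v)=\iota_vL_v^{-1}(e_\lambda\Omega_X)$. The first formula follows, since $e_\lambda\Omega_X$ is closed and $L_v$ commutes with $d$. The second follows from Stokes' theorem, since $e_\lambda\Omega_X$ does not involve $dt$. The third is clear from the definition. If $v\in F^0$, then both $\iota_v$ and $d$ preserve $F^g$.
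\end{proof}

Choose a $\Pi$-invariant hermitian metric on the bundle $F^0$ over $S\times\cE$. Since $H_\bbC=F^0\oplus\ol{F^0}$, a nonzero $\lambda\in H_\bbR^\vee$ does not vanish on $F^0$. Let $v_\lambda$ be the shortest vector in $F^0$ with $\lambda(v_\lambda)=1$. It is smooth in all variables, and $v_{a\lambda}=a^{-1}v_\lambda$ for $a\in\bbR^\times$. Put $c(\lambda):=\sum_{t\in T}\varphi(t)e_\lambda(-t)$, so that $c(0)=0$, and let
\begin{align*}
 \xi&:=(2\pi i)^g\sum_{\lambda\neq0}c(\lambda)\xi_\lambda(v_\lambda),&
 \alpha&:=\frac{(2\pi i)^g}{2}\sum_{\lambda\neq0}c(\lambda)\psi_\lambda(v_\lambda),&
 \eta&:=\xi+d\alpha.
\end{align*}

\begin{proposition}\label{prop: triple}
These series define $\Pi$-invariant currents on $X\times\cE$, which are smooth on $U_\varphi\times\cE$. The triple $(\alpha,\eta,\xi)$ represents $r(\pol_\varphi)$, up to a sign depending only on $g$.
\end{proposition}

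\begin{proof}
Each coefficient of the series is a finite sum of expressions
\[
 \varphi(t)\sum_{\lambda\neq0}\sigma(\lambda)e_\lambda(x-t),
\]
where $\sigma$ is homogeneous in $\lambda$, and smooth in $\lambda\neq0$ and in the parameters. By Poisson summation, such a series is a distribution which is smooth away from $x=t$. The invariance under $\Pi$ and under monodromy follows from the invariance of the metric.

By Lemma \ref{lem: xi}, we have $\xi\in F^g$, the current $(2\pi i)^{-g}\eta$ is the real part of $(2\pi i)^{-g}\xi$, and
\[
 d\eta=d\xi=(2\pi i)^g\sum_\lambda c(\lambda)e_\lambda\Omega_X=(2\pi i)^g\delta_{D_\varphi}.
\]
Thus the triple is a cocycle on $U_\varphi\times\cE$. It is killed by $\sum_{t\in T}t$, since $c(\lambda)=0$ whenever $e_\lambda$ is trivial on $T$. As $H^{2g-1}_Z(X,\bbC)=0$, its residue is determined by its images in $H^{2g}_Z(X,\bbR(g))$ and $H^{2g}_Z(X,\Omega_X^{\geq g})$. Up to a common sign, these are the classes of $d\eta$ and $d\xi$, and so they are the cycle classes of $D_\varphi$. We conclude by Proposition \ref{prop: pol}.
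\end{proof}

\section{Motivic Classes on Kuga--Sato Varieties}\label{sec: KS}

In this section, we fix our conventions for Shimura curves and define the classes of the main theorem.

\subsection{Shimura Curves and Their Cohomology}

Let $\cO\subset B$ be a maximal order, $d_B$ the discriminant, and $\Nrd$, $\Trd$ the reduced norm and trace. We write $B_\fin$ for the finite adeles of $B$, $\wh\cO\subset B_\fin$ for the closure of $\cO$, and $\|h\|$ for the adelic absolute value of $\Nrd h$, where $h\in B_\fin^\times$. Let $K_N\subset\wh\cO^\times$ be the principal congruence subgroup of level $N\geq3$. Fix an isomorphism $B_\bbR\cong M_2(\bbR)$. For $\tau\in\frH^\pm:=\bbC\setminus\bbR$, consider the column and row vectors
\[
 a(\tau):={}^t(\tau,1),\qquad b(\tau):=(1,-\tau).
\]

The curve $C_N$ is the fine moduli space over $\bbQ$ of abelian surfaces with a left $\cO$-action and a full level $N$ structure. It is smooth and projective, and
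\[
 C_N(\bbC)=B^\times\backslash(\frH^\pm\times B_\fin^\times/K_N).
\]
The fiber of $A$ at $(\tau,h)$ is $B_\bbR/(B\cap\wh\cO h^{-1})$, with $F^0=\{x\in B_\bbC\mid xa(\tau)=0\}$. An element $\gamma\in B^\times$ identifies the fibers at $(\tau,h)$ and $(\gamma\tau,\gamma h)$ by $x\mapsto x\gamma^{-1}$. The level structure attaches to $x\in N^{-1}\wh\cO/\wh\cO$ the torsion section with value $xh^{-1}$.

The group $\Gamma:=B^\times\cap K_N$ is a torsion-free cocompact subgroup of $\mathrm{SL}_2(\bbR)$. With $\frH$ the upper half plane, $\Gamma\backslash\frH$ is the connected component of $C_N(\bbC)$ given by $h=1$. The group $\wh\cO^\times$ acts on $A\to C_N$ by changing the level structure, and it permutes the components transitively.

Let $\bbH$ be the local system $H_1(A/C_N,\bbQ)$, with fiber $B$. For $k\geq0$, we put
\[
 \bH_N:=H^1(C_N(\bbC),\bbH^{\otimes k}),\qquad \bH:=\varinjlim_N\bH_N.
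\]
A form with values in $\bbH_\bbC^{\otimes k}$ is a family of $B_\bbC^{\otimes k}$-valued forms $\omega(h)$ on $\frH^\pm$ such that $\omega(\gamma h)=\gamma_*\omega(h)$. Here $\gamma_*$ denotes transport by $\tau\mapsto\gamma\tau$ and $x\mapsto x\gamma^{-1}$. Right translation in $h$ gives a representation $\rho$ of $B_\fin^\times$ on $\bH$. It commutes with the involution $F_\infty$ given by pullback along $\tau\mapsto\ol\tau$. We denote the $(-1)$-eigenspace of $F_\infty$ by a superscript $-$.

Under right multiplication by $M_2(\bbC)$, the space $B_\bbC^{\otimes k}$ is a sum of copies of $\Sym^j\otimes\det^l$ with $j+2l=k$. The isotypic components are defined over $\bbQ$, and give a decomposition $\bH=\bigoplus_j\bH^{(j)}$. By the Eichler--Shimura isomorphism, $\bH^{(j)}\otimes\bbC$ is a sum of finite parts of automorphic representations of $B^\times$ whose archimedean component is a twist of the discrete series of weight $j+2$.

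For $p\nmid Nd_B$, let $T_p$ and $S_p$ be the integrals of $\rho(h^{-1})$ over $\cO_p^\times\operatorname{diag}(p,1)\cO_p^\times$ and $p\cO_p^\times$. We normalize Haar measures by $\vol(\cO_p^\times)=1$.

\begin{definition}\label{def: Hf}
Let $f=\sum a_nq^n$ be a normalized newform of weight $j+2$ and character $\varepsilon$, with field of coefficients $E$, and let $k=j+2l$. We define $\bH_f\subset\bH_N^{(j)}$ to be the largest subspace on which the algebra $\bbQ[T_p,S_p\mid p\nmid Nd_B]$ acts through the surjection onto $E$ given by $T_p\mapsto p^la_p$ and $S_p\mapsto p^k\varepsilon(p)$.
\end{definition}

Thus $(1-T_pp^{-s}+pS_pp^{-2s})^{-1}$ acts on $\bH_f$ as the Euler factor of $L(f,s-l)$.

Contraction with the volume form identifies $\bbH$ with the local system of third cohomology groups of the fibers of $A$. Hence $\bH_N$ is a direct summand of $H^{3k+1}(A^k(\bbC),\bbQ)$. As a Hodge structure, it is a summand of $H^{3k+1}(A^k(\bbC),\bbQ(2k))$. The projector $\pr$ onto $\bH_N$ is a polynomial in the endomorphisms $[2]$ of the $k$ factors, so it is induced by an algebraic correspondence.

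From now on, let $g:=2k+2$. Since $\dim A^k=2k+1<g$, we have
\begin{align*}
 H^{3k+2}_\sD(A^k(\bbC),\bbR(g))&=H^{3k+1}(A^k(\bbC),\bbC/\bbR(g))\\
 &=H^{3k+1}(A^k(\bbC),\bbR(2k+1)).
\end{align*}
We define
\[
 \reg:=(2\pi i)^{-2k-1}\pr\circ\, r\colon H^{3k+2}_\sM(A^k,\bbQ(g))\rightarrow\bH_N\otimes\bbR.
\]
In this normalization, the subspace $\bH_f(1)^+$ of the introduction corresponds to $\bH_f^-$.

\subsection{Zeta Integrals}

Let $\varphi$ be a finitely supported function on $B_\fin/\wh\cO$, and let $\wh\cO^\vee$ be the dual of $\wh\cO$ with respect to $\Trd$. We put
\[
 \Phi(\lambda):=\sum_{x\in B_\fin/\wh\cO}\varphi(x)\exp\bigl(-2\pi i\Trd(x\lambda)\bigr)\qquad(\lambda\in\wh\cO^\vee),
\]
where $\Trd(x\lambda)$ is taken in $\bbQ/\bbZ$, and we extend $\Phi$ by zero to $B_\fin$. Consider the operators
\begin{align*}
 Z(\varphi,s)&:=\int_{B_\fin^\times}\varphi(h)\|h\|^s\rho(h^{-1})\,dh,&
 \wh Z(\varphi,s)&:=\int_{B_\fin^\times}\Phi(h)\|h\|^{2-s}\rho(h)\,dh
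\end{align*}
on $\bH\otimes\bbC$. Grouped by the value of $\|h\|$, they are Dirichlet series in $s$ and in $-s$ respectively. If $\varphi$ is $\bbQ$-valued, the coefficients of $Z(\varphi,s)$ preserve $\bH$. We use the following results of Godement and Jacquet \cite{GJ72} (see also \cite[\S\S14--16]{JL70}).

\begin{theorem}\label{thm: GJ}
Consider an irreducible constituent of $\bH^{(j)}\otimes\bbC$. Let $f$ be the complex newform which corresponds to it as in Definition \ref{def: Hf}, and let $\ol f$ be the conjugate newform.
\begin{enumerate}
\item The operators $Z(\varphi,s)$ and $\wh Z(\varphi,s)$ are the products of $L(f,s-l)$ and $L(\ol f,j+2+l-s)$ respectively with finite Dirichlet series. If $p\nmid d_B$, the local integral of the characteristic function of $\cO_p$ acts on $\cO_p^\times$-invariant vectors as the Euler factor.
\item Let $\Gamma_\bbC(s)=2(2\pi)^{-s}\Gamma(s)$. For a constant $c_0\in\bbQ^\times$ depending only on $B$ and $j$, we have
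\[
 \Gamma_\bbC(j+2+l-s)\,\wh Z(\varphi,s)=c_0\,i^j\,\Gamma_\bbC(s-l)\,Z(\varphi,s).
\]
\end{enumerate}
\end{theorem}

Since $j+2+l>(j+3)/2$, the Dirichlet series $\wh Z(\varphi,s)$ converges at $s=0$. The function $\Gamma_\bbC(s-l)$ has a simple pole at $s=0$ with residue in $(2\pi)^l\bbQ^\times$. Hence on $\bH^{(j)}\otimes\bbC$, we have
\begin{equation}\label{eq: FE}
 \wh Z(\varphi,0)=c_1(2\pi i)^{k+2}Z'(\varphi,0)
\end{equation}
with $c_1\in\bbQ^\times$ depending only on $B$, $j$ and $l$.

\subsection{Construction of the Motivic Classes}\label{ssec: classes}

In this subsection and in \S\ref{sec: reg}, we assume that $N$ is divisible by two distinct odd primes. Drinfeld's moduli stack of abelian surfaces with a special $\cO$-action is proper over $\bbZ$ (see \cite[Chapter 3]{KRY06}). Its normalization in $C_N$ is a scheme, since in each characteristic one of the two primes gives a rigidifying level structure. By \cite{Lip78}, we obtain a regular proper flat model $\cC$ of $C_N$ over $\bbZ$, on which $A$ extends to an abelian scheme $\cA$ with $\cO$-action. The $N$-torsion sections extend to $\cC$ by normality.

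\begin{definition}
A function $\varphi\colon N^{-1}\wh\cO/\wh\cO\to\bbQ$ is \emph{admissible} if $\sum_x\varphi(x)=0$, and the order of each point in its support is divisible by at least two primes.
\end{definition}

A section in the support of an admissible $\varphi$ does not meet the zero section of $\cA$, since torsion prime to the residue characteristic is \'etale.

We apply \S\ref{sec: pol} to the abelian scheme $X=\cA\times_\cC\cA^k$ of relative dimension $g$, with
\[
 T=(N^{-1}\wh\cO/\wh\cO)\times0,\qquad \Pi=(N\cO)^k\rtimes\Gamma,\qquad\cE=\frH\times B_\bbR^k.
\]
An element $(\nu,\gamma)\in\Pi$ acts on $X$ and $\cE$ by
\[
 (x,y)\mapsto(\gamma x,\,y+\nu\gamma x),\qquad(w,n)\mapsto(\gamma w,\,n\gamma^{-1}+\nu).
\]
It fixes $T$ and $0\times\cA^k$ pointwise. For admissible $\varphi$, we have $0\times\cA^k\subset U_\varphi$.

The manifold $\cE/\Pi$ is a compact oriented torus bundle over $\Gamma\backslash\frH$ of dimension $4k+2$. Let $\Omega$ be the volume form on $B_\bbR$ for which $\cO$ has covolume one. It is a rational multiple of the standard volume form on $M_2(\bbR)$, since the discriminant of the trace form on $\cO$ is $-d_B^2$. Consider a class
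\[
 \omega\in H^1(\Gamma\backslash\frH,\bbH^{\otimes k})\subset\bH_N.
\]
Replacing a coefficient $x_1\otimes\cdots\otimes x_k$ by the form $\bigwedge_r(\iota_{x_r}\Omega)(dn_r)$, we obtain a class in $H^{3k+1}(\cE/\Pi,\bbQ)$. We denote its Poincar\'e dual by $[\omega]\in H_{k+1}(\Pi,\bbQ)$.

\begin{definition}
We define
\[
 \Theta_\varphi(\omega)\in H^{3k+2}_{\sM/\bbZ}(A^k,\bbQ(g))
\]
to be the restriction to the generic fiber of the slant product of $\pol_\varphi|_{0\times\cA^k}\in H^{4k+3}_\sM(\cA^k/\Pi,\bbQ(g))$ with $[\omega]$.
\end{definition}

This class is integral because $\cA^k$ is a regular proper flat model of $A^k$.

\section{Calculation of the Regulator}\label{sec: reg}

In this section, we calculate $\reg\Theta_\varphi(\omega)$ for admissible $\varphi$. We first write it as the integral of $\omega$ against an explicit kernel, and then evaluate the integral.

\subsection{Restriction of the Polylogarithm}

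The following lemma is needed only when $k=0$. For $k>0$, all the series below converge absolutely.

\begin{lemma}\label{lem: sum}
Let $c$ be a periodic function of mean zero on a lattice in $B$, with $c(0)=0$. Let $\sigma$ be a function on $B_\bbR^\times$, homogeneous of degree $\leq-4$, whose restrictions to $\{\Nrd>0\}$ and $\{\Nrd<0\}$ extend smoothly to their closures in $B_\bbR\setminus\{0\}$. Then
\[
 \lim_{\epsilon\to0+}\sum_\lambda c(\lambda)\sigma(\lambda)e^{-\epsilon|\lambda|^2}=\lim_{R\to\infty}\sum_{|\Nrd\lambda|\leq R}c(\lambda)\sigma(\lambda).
\]
Each sum converges absolutely, and both limits exist, locally uniformly in any smooth parameters of $\sigma$.
\end{lemma}

\begin{proof}
Tile $B_\bbR$ by period parallelotopes of $c$. A tile at distance $t\geq1$ from the origin contributes $O(t^{-4})$ to either sum. If it meets none of the quadrics $\Nrd=0,\pm R$, it contributes $O(t^{-5})$, since $c$ has mean zero. Among the $O(t^4)$ tiles at distance between $t$ and $2t$, only $O(t^3)$ meet a given quadric. These bounds are uniform in $\epsilon$ and $R$, and the quadrics $\Nrd=\pm R$ lie at distance $\gg\sqrt R$. Hence both limits are equal to the sum of $c\sigma$ taken tile by tile. For fixed $R$, the region $|\Nrd|\leq R$ also meets only $O(t^3)$ of these tiles, which gives the absolute convergence.
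\end{proof}

Sums over $\lambda\in B^\times$ will be understood in this sense. For $\lambda\in B_\bbR^\times$, $w\in\frH$ and $\tau\in\frH^\pm$, choose $z\in\{w,\ol w\}$ so that $\lambda z$ and $\tau$ lie in opposite half planes. We put
\[
 u_\lambda(w,\tau):=\frac{a(z)\,b(\tau)}{b(\tau)\,\lambda\,a(z)}\in F^0\subset B_\bbC.
\]
The denominator is nonzero by the choice of $z$. It is also nonzero for a real matrix $\lambda$ of rank one, so $u_\lambda$ has the smoothness required in Lemma \ref{lem: sum}. For $\gamma\in\Gamma$, we have
\begin{equation}\label{eq: u}
\begin{gathered}
 \Trd(u_\lambda\lambda)=1,\qquad u_{\lambda\gamma^{-1}}(\gamma w,\tau)=\gamma\,u_\lambda(w,\tau),\\
 u_\lambda(w,\lambda\tau)=u_1(w,\tau)\lambda^{-1}.
\end{gathered}
\end{equation}
Extend $\Omega$ to a holomorphic form on $B_\bbC$, and let $\Lambda$ be its contraction with the Euler vector field. With $u_t:=(1-t)u_\lambda+t\ol{u_\lambda}$, we define a $B_\bbC^{\otimes k}$-valued $2$-form on $\frH\times\frH^\pm$ by
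\[
 \kappa_\lambda:=\int_{t\in[0,1]}u_t^{\otimes k}\,\Lambda(u_t).
\]
In the product $\omega\wedge\kappa_\lambda$ below, $\omega$ is a closed form in the variable $w$, and the coefficients are multiplied in the algebra $B_\bbC^{\otimes k}$.

\begin{proposition}\label{prop: kernel}
For a constant $c_2\in\bbQ^\times$ depending only on $N$ and $k$, the class $\reg\Theta_\varphi(\omega)$ is represented by the family of $1$-forms
\[
 h\longmapsto c_2(2\pi i)^{-k-3}\,\|h\|^{-2}\int_{\Gamma\backslash\frH}\omega\wedge\sum_{\lambda\in B^\times}\Phi(h^{-1}\lambda)\,\kappa_\lambda.
\]
\end{proposition}

\begin{proof}
Let $Y=0\times A^k(\bbC)$. Since $\dim Y<g$, forms in $F^g$ or $\ol F{}^g$ restrict to zero on $Y\times\cE$. By Proposition \ref{prop: triple}, the restriction of $r(\pol_\varphi)$ is therefore given by the closed form $\pm\alpha|_{Y\times\cE}$.

Averaging over the translations in the fibers of $Y\to C_N(\bbC)$ does not change the class of this form. It retains the characters $e_\lambda$ which are trivial on $Y$. At $(\tau,h)$, these are $\exp(2\pi i\Trd(x\lambda))$ with $\lambda\in B\cap h\wh\cO^\vee$, and $c(\lambda)=\Phi(h^{-1}\lambda)$. The mean of $c$ is $\varphi(0)=0$, and every nonzero $\lambda$ is invertible since $B$ is a division algebra.

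On invariant forms, the projector $\pr$ takes the component of degree $3$ in each of $dy_1,\ldots,dy_k$. The form $\iota_vL_v^m\Omega_X$ contains $2g-1-m$ vertical differentials, so only the term $m=k+3$ contributes. It is homogeneous of degree $-k-4$ in $\lambda$. If a distribution on a torus is smooth near $x=0$, then convolution with the heat kernel shows that its value there is the first limit in Lemma \ref{lem: sum}. Hence the projected class is represented by
\begin{equation}\label{eq: restricted}
 \pm\frac{(2\pi i)^g}{2}\sum_{\lambda\in B^\times}\Phi(h^{-1}\lambda)\,\pr\psi_\lambda(v_\lambda)|_{Y\times\cE}.
\end{equation}

We next replace $v_\lambda$ by
\[
 v'_\lambda:=(u_\lambda,n_1u_\lambda,\ldots,n_ku_\lambda),\qquad(w,n)\in\cE.
\]
By \eqref{eq: u}, this family is equivariant for $\Pi$ and $B^\times$, takes values in $F^0$, and satisfies $\lambda(v'_\lambda)=1$. Let $v_s=(1-s)v_\lambda+sv'_\lambda$. The form $\xi_\lambda((1-t)v_s+t\ol{v_s})$ is closed on $Y\times\cE\times[0,1]^2$, because $\Omega_X|_Y=0$. It vanishes on the sides $t=0$ and $t=1$, where it lies in $F^g$ and $\ol F{}^g$. Let $\chi_\lambda$ be its integral over the square. Stokes' theorem gives
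\[
 \psi_\lambda(v_\lambda)-\psi_\lambda(v'_\lambda)=\pm d\chi_\lambda\qquad\text{on }Y\times\cE.
\]
Lemma \ref{lem: sum} applies to $\pr\chi_\lambda$ and all its derivatives, so $\sum_\lambda\Phi(h^{-1}\lambda)\pr\chi_\lambda$ is a smooth invariant form. Thus we may use $v'_\lambda$ in \eqref{eq: restricted}.

It remains to calculate $\xi_\lambda(v)|_Y$ for $v=(u,n_1u,\ldots,n_ku)$. The volume form of the fiber of $A$ at $(\tau,h)$ is $\Omega_h=\|h\|^{-2}\Omega$. The operator $\exp(sL_v)$ substitutes $dx+s\,du$ for $dx$, and $dy_r+s\,d(n_ru)$ for $dy_r$. Since $\Omega_X$ is invariant under the shears $y_r\mapsto y_r-n_rx$, we obtain
\[
 \exp(sL_v)\Omega_X=\Omega_h(dx+s\,du)\wedge\bigwedge_{r=1}^k\Omega_h\bigl(dy_r-n_r\,dx+s\,(dn_r)u\bigr).
\]
The contraction $\iota_v$ kills the last $k$ factors. Setting $dx=0$, we find
\[
 \iota_v\exp(sL_v)\Omega_X\big|_Y=s^3\,\|h\|^{-2}\Lambda(u)\wedge\bigwedge_{r=1}^k\Omega_h\bigl(dy_r+s\,(dn_r)u\bigr).
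\]
Recall that $x\in\bbH$ is identified with the form $(\iota_x\Omega_h)(dy_r)$. The coefficient of $s^{k+3}$ then gives
\[
 \pr\xi_\lambda(v)|_Y=\pm\frac{(k+3)!}{(2\pi i)^{k+4}}\,\|h\|^{-2}\Lambda(u)\wedge\bigl((dn_1)u\otimes\cdots\otimes(dn_k)u\bigr).
\]
The slant product with $[\omega]$ is the integral over $\cE/\Pi$ against the form attached to $\omega$ in \S\ref{ssec: classes}. Up to a nonzero rational factor, integration over the torus fiber substitutes the coefficient of $\omega$ for $dn_1\otimes\cdots\otimes dn_k$. Finally, the exponent of $2\pi i$ in $\reg$ is $g-(k+4)-(2k+1)=-k-3$.
\end{proof}

\subsection{The Reproducing Property}

We next show that $\kappa_1$ acts on harmonic forms as a multiple of the Bergman kernel.

\begin{lemma}\label{lem: Bergman}
Let $\omega$ be the harmonic representative of a class in $\bH_N^{(j)}\otimes\bbC$ supported on $\Gamma\backslash\frH$, regarded as a form on $\frH^\pm$ which vanishes on the lower half plane. Then
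\[
 \int_{w\in\frH}\omega\wedge\kappa_1=2\pi i\,c_3\,(1-F_\infty)\omega,
\]
where $c_3\in\bbQ^\times$ depends only on $B$, $j$ and $l$.
\end{lemma}

\begin{proof}
Both complex conjugation and the substitution $\tau\mapsto\ol\tau$ replace $u_t$ by $u_{1-t}$, and hence $\kappa_1$ by $-\kappa_1$. It therefore suffices to treat $\tau\in\frH$ and holomorphic $\omega$. We may assume that
\[
 \omega=\phi(w)\,\theta(b(w)^j)\,dw,
\]
where $\phi$ is a holomorphic form of weight $j+2$ for $\Gamma$, and $\theta\colon\Sym^j\otimes\det^l\to B_\bbC^{\otimes k}$ is equivariant for right multiplication by $M_2(\bbC)$.

Write $a=a(\ol w)$ and $b=b(\tau)$, and put
\[
 \mu=(\ol w-\tau)^{-1},\qquad y=\ol w-w,\qquad y'=\tau-\ol\tau,\qquad\delta=yy'|\mu|^2.
\]
Then $u_t=p\,ab+p'\,\ol a\ol b$, with $p=(1-t)\mu$ and $p'=t\ol\mu$. Since $b(w)a=y$ and $b(w)\ol a=0$, we have
\[
 b(w)u_t=(1-t)\,y\mu\,b,\qquad\det u_t=t(1-t)\delta.
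\]
Hence
\begin{equation}\label{eq: coefficient}
 \theta(b(w)^j)\,u_t^{\otimes k}=(1-t)^{j+l}t^l\,(y\mu)^j\delta^l\,\theta(b^j).
\end{equation}
Modulo $ab$ and $\ol a\ol b$, we have
\[
 du_t\equiv\Bigl(p'\frac{dw}{y}-p\frac{d\tau}{y'}\Bigr)a\ol b+\Bigl(p'\frac{d\ol\tau}{y'}-p\frac{d\ol w}{y}\Bigr)\ol ab.
\]
The value of $\Omega$ on the basis $ab,a\ol b,\ol ab,\ol a\ol b$ is a nonzero rational multiple of $(yy')^2$. Up to this factor and a sign, the part of $\Lambda(u_t)$ containing $dt$ is thus
\[
 (yy')^2|\mu|^2\,dt\wedge\Bigl(p'\frac{dw}{y}-p\frac{d\tau}{y'}\Bigr)\wedge\Bigl(p'\frac{d\ol\tau}{y'}-p\frac{d\ol w}{y}\Bigr).
\]
The only term which contains $d\ol w$ but not $dw$ is $(1-t)^2\delta\mu^2\,dt\wedge d\tau\wedge d\ol w$. By \eqref{eq: coefficient}, our integral is a fixed nonzero rational multiple of
\[
 \int_0^1(1-t)^{j+l+2}t^l\,dt\cdot\int_\frH\phi(w)\,y^j\mu^{j+2}\delta^{l+1}\,dw\wedge d\ol w\cdot\theta(b^j)\,d\tau.
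\]
The first factor is a positive rational number. For the second, let $\zeta=(w-\tau)/(w-\ol\tau)$ and $\beta=(w-\ol\tau)/y'$. Then
\[
 \delta=1-|\zeta|^2,\qquad y\mu=\delta\beta,\qquad\mu^2\,dw\wedge d\ol w=-\beta^2\,d\zeta\wedge d\ol\zeta.
\]
The function $\phi\beta^{j+2}$ is holomorphic in $\zeta$, takes the value $\phi(\tau)$ at $\zeta=0$, and is $O(\delta^{-(j+2)/2})$. By the mean value property, the second factor equals
\[
 -\int_{|\zeta|<1}\phi\,\beta^{j+2}(1-|\zeta|^2)^{j+l+1}\,d\zeta\wedge d\ol\zeta=\frac{2\pi i}{j+l+2}\,\phi(\tau).\qedhere
\]
\end{proof}

\subsection{The Regulator Formula}

\begin{theorem}\label{thm: regulator}
Let $\varphi$ be admissible, and let $\omega\in\bH_N^{(j)}$ be supported on $\Gamma\backslash\frH$. Then
\[
 \reg\Theta_\varphi(\omega)=c\,Z'(\varphi,0)(1-F_\infty)\omega,
\]
where $c\in\bbQ^\times$ depends only on $B$, $N$, $j$ and $l$.
\end{theorem}

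\begin{proof}
Take $\omega$ harmonic, as in Lemma \ref{lem: Bergman}. The function $\Phi$ is right $K_N$-invariant, so we may unfold the integral of Proposition \ref{prop: kernel} by \eqref{eq: u}. Right multiplication by $\lambda^{-1}$ multiplies $\Omega$ by $(\Nrd\lambda)^{-2}=\|\lambda\|^2$. Hence $\kappa_\lambda=\|\lambda\|^2\lambda_*\kappa_1$, where $\lambda_*$ acts on $\tau$ and on the coefficients. By Lemma \ref{lem: Bergman}, the class $\reg\Theta_\varphi(\omega)$ is represented by
\[
 h\longmapsto c_2c_3(2\pi i)^{-k-2}\sum_{\lambda\in B^\times/\Gamma}\Phi(h^{-1}\lambda)\,\|h^{-1}\lambda\|^2\,\lambda_*(1-F_\infty)\omega.
\]
As a form on $C_N(\bbC)$, the form $\omega$ is the family $h\mapsto\sum_{\lambda\in B^\times/\Gamma}1_{K_N}(h^{-1}\lambda)\,\lambda_*\omega$. The sum in the last display is therefore $\vol(K_N)^{-1}\wh Z(\varphi,0)(1-F_\infty)\omega$. The order of summation of Lemma \ref{lem: sum} is that of this Dirichlet series. The assertion now follows from \eqref{eq: FE}.
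\end{proof}

\section{The Beilinson Conjecture}\label{sec: main}

In this section, we deduce the main theorem by choosing $\varphi$ suitably. We return to an arbitrary level $N\geq3$, and let $f$ and $\bH_f\subset\bH_N^{(j)}$ be as in Definition \ref{def: Hf}.

\subsection{Choice of the Divisor}

Let $\Sigma$ be the set of primes dividing $Nd_B$, and fix two distinct odd primes $q_1,q_2\notin\Sigma$. For $q\in\{q_1,q_2\}$, let $\varphi_q$ be the function on $B_q/\cO_q$ with Fourier transform
\[
 \Phi_q=1_{\cO_q^\times}-\frac{q^2}{q+1}\,1_{\cO_q^\times\operatorname{diag}(q,1)\cO_q^\times}.
\]
The function $\Phi_q$ is $\bbQ$-valued and invariant under $\bbZ_q^\times$, so $\varphi_q$ is $\bbQ$-valued. Since $\Phi_q(0)=0$, the values of $\varphi_q$ sum to zero. The double coset has $(q+1)q^{-2}$ times the additive volume of $\cO_q^\times$, so $\Phi_q$ has mean zero and $\varphi_q(0)=0$.

Let $\mathcal S$ be the $\bbQ$-vector space of functions
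\[
 \varphi=\varphi_\Sigma\otimes\varphi_{q_1}\otimes\varphi_{q_2}\otimes\bigotimes_{p\notin\Sigma\cup\{q_1,q_2\}}1_{\cO_p},
\]
where $\varphi_\Sigma$ is any finitely supported $\bbQ$-valued function on $\prod_{p\in\Sigma}B_p/\cO_p$. Every $\varphi\in\mathcal S$ is admissible at a sufficiently divisible level. Let $e_N$ be the projector of $\bH$ onto $\bH_N$.

\begin{lemma}\label{lem: span}
We have $\sum_{\varphi\in\mathcal S}e_NZ'(\varphi,0)\bH_f^-=L'(f,-l)\cdot\bH_f^-$ in $\bH_f\otimes\bbR$.
\end{lemma}

\begin{proof}
The coefficients of the Dirichlet series $e_NZ(\varphi,s)$ preserve $\bH_N$. They commute with $F_\infty$, and with $T_p$ and $S_p$ for $p\notin\Sigma$. Hence they are $E$-linear endomorphisms of $\bH_f^-$. The same then holds for the coefficients of
\[
 P_\varphi(s):=L(f,s-l)^{-1}e_NZ(\varphi,s),
\]
which is a finite Dirichlet series by Theorem \ref{thm: GJ} (1). Since $L(f,-l)=0$, we obtain
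\[
 e_NZ'(\varphi,0)=L'(f,-l)P_\varphi(0),\qquad P_\varphi(0)\in\operatorname{End}_E(\bH_f^-).
\]
We must show that the images of the $P_\varphi(0)$ span $\bH_f^-$. This may be checked over $\bbC$. By \eqref{eq: FE}, it suffices to find $\varphi\in\mathcal S\otimes\bbC$ for which $\wh Z(\varphi,0)$ is an automorphism of $\bH_f\otimes\bbC$.

Choose $\varphi_\Sigma$ so that its Fourier transform is the characteristic function of the $\Sigma$-part of $K_N$. The local integral at $\Sigma$ then acts as a positive scalar. The local integral at $q\in\{q_1,q_2\}$ is $1-(q+1)^{-1}T_qS_q^{-1}$. It is invertible, since the eigenvalues of $T_qS_q^{-1}$ have absolute value at most $2q^{(1-k)/2}<q+1$ by Deligne's bound. For each complex embedding of $E$, the remaining primes contribute a partial Euler product of $L(\ol f,j+2+l)$. It converges absolutely, and so is nonzero.
\end{proof}

\subsection{The Main Theorem}

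\begin{theorem}\label{thm: main}
Let $N\geq3$, let $f$ be a newform of weight $j+2\geq2$, and let $k=j+2l$ with $l\geq0$. The image of
\[
 r\colon H^{3k+2}_{\sM/\bbZ}(A^k,\bbQ(2k+2))\rightarrow H^{3k+1}(A^k(\bbC),\bbR(2k+1))^+
\]
contains $L'(f,-l)\cdot\bH_f(1)^+$.
\end{theorem}

\begin{proof}
Algebraic correspondences preserve the integral part of motivic cohomology \cite{Sch00} and commute with $r$. Since $\pr$ is algebraic, it suffices to show that the image of the integral classes under $\reg$ contains $L'(f,-l)\cdot\bH_f^-$. By Lemma \ref{lem: span}, it suffices to show that it contains $e_NZ'(\varphi,0)x$ for every $\varphi\in\mathcal S$ and $x\in\bH_f^-$.

Choose a multiple $N'$ of $Nq_1q_2$ which kills the support of $\varphi$. Since $\wh\cO^\times$ permutes the components of $C_{N'}(\bbC)$ transitively, we may write $x=\sum_\nu\rho(h_\nu)\omega_\nu$, where $h_\nu\in\wh\cO^\times$ and each $\omega_\nu\in\bH^{(j)}_{N'}$ is supported on the component $h=1$. The functions $\varphi_\nu(y):=\varphi(h_\nu yh_\nu^{-1})$ are admissible, and
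\[
 \rho(h_\nu)Z(\varphi_\nu,s)=Z(\varphi,s)\rho(h_\nu).
\]
Each $\rho(h_\nu)$ is induced by an automorphism of the Kuga--Sato variety of level $N'$. By Theorem \ref{thm: regulator}, the integral class $\sum_\nu\rho(h_\nu)\Theta_{\varphi_\nu}(\omega_\nu)$ has regulator
\[
 c\,Z'(\varphi,0)(1-F_\infty)x=2c\,Z'(\varphi,0)x,\qquad c\in\bbQ^\times.
\]
Its pushforward to level $N$ is an integral class whose regulator is a nonzero rational multiple of $e_NZ'(\varphi,0)x$. This proves the theorem.
\end{proof}

\end{document}
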